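\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Radial Barotropic Euler Flow: Non-uniqueness of solutions with a single shock}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniqueness fails for the three-dimensional Euler system with $p=\rho^\gamma/\gamma$ within the class of radial, piecewise smooth solutions. For every $\gamma>1$ there is a $C^\infty$ radial flow, with density vanishing only at the center, which focuses in finite time and then admits a continuum of radial continuations. Each continuation is $C^\infty$ on both sides of a single Lax shock. For every $\gamma\geq1$, including the isothermal case, the same happens, with any prescribed finite smoothness, for certain bounded data without vacuum. These data are smooth off the origin, and near it they are arbitrarily close to a uniform inflow.

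Convex integration is not used. The gas behind a strong shock acts as an almost lossless resonator. A modulated inflow excites one of its modes by parametric resonance, during infinitely many periods which accumulate at the time of focusing.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We study the density $\rho$ and velocity ${\bf u}$ of a gas in $\RR^3$ governed by
\begin{equation}\label{euler}
\rho_t+\dv(\rho{\bf u})=0,\qquad (\rho{\bf u})_t+\dv(\rho{\bf u}\otimes{\bf u})+\nabla p=0,\qquad p=\frac{\rho^\gamma}{\gamma},\quad\gamma\geq1.
\end{equation}
The sound speed is $c=\rho^\theta$, where $\theta=\frac{\gamma-1}{2}$. All flows below are radial: $\rho=\rho(t,r)$ and ${\bf u}=u(t,r){\bf x}/r$ with $r=|{\bf x}|$. Where such a flow is smooth and $\rho>0$, the system is equivalent to
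\begin{align}
\big(\pa_t+(u\pm c)\pa_r\big)\Big(u\pm\frac c\theta\Big)&=\mp\frac{2uc}{r}&&(\gamma>1),\label{char1}\\
\big(\pa_t+(u\pm 1)\pa_r\big)\big(u\pm\log(r^2\rho)\big)&=\frac2r&&(\gamma=1).\label{char2}
\end{align}
Conservation of mass says that the form $r^2\rho\,(dr-u\,dt)$ is closed. We call any primitive $\cM$ of this form a \emph{mass function}. Our results, and the earlier work on the problem, are described in Section \ref{discussion}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rankine-Hugoniot and entropy conditions for accretion shocks}\label{RH}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let two smooth flows meet along $r=R(t)$. The subscripts $-$ and $+$ refer to the inner and the outer one. The Rankine-Hugoniot conditions are
\begin{equation}\label{rh}
\rho_-(\dot R-u_-)=\rho_+(\dot R-u_+)=:\jmath,\qquad \jmath\,(u_--u_+)=p_--p_+.
\end{equation}
Suppose that $\jmath>0$ and $\rho_->\rho_+$. Then $\jmath^2=(p_--p_+)/(\rho_+^{-1}-\rho_-^{-1})$. As $p$ is a convex function of $1/\rho$, it follows that $\rho_+c_+<\jmath<\rho_-c_-$. Hence
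\begin{equation}\label{lax}
u_++c_+<\dot R<u_-+c_-,\qquad u_-<\dot R.
\end{equation}
The discontinuity is therefore a Lax 2-shock, and it dissipates mechanical energy \cite{daf}.

We shall use a version of \eqref{rh} in which $\dot R$ does not appear. Suppose that $\rho_->\rho_+$ and $u_->u_+$, and that along the curve
\begin{equation}\label{rh2}
\cM_-=\cM_+,\qquad p_-=p_++\frac{\rho_+(u_--u_+)^2}{1-\rho_+/\rho_-}.
\end{equation}
Differentiating the first relation gives \eqref{rh}$_1$. Thus $u_--u_+=\jmath(\rho_+^{-1}-\rho_-^{-1})$ and $\jmath>0$, and the second relation becomes \eqref{rh}$_2$.

\begin{definition}\label{single}
A \emph{single-shock flow of class $C^N$} on $0<t\leq t_1$ is a radial flow with $\rho>0$, together with a curve $r=R(t)>0$ with $R(0+)=0$, such that:
\begin{itemize}
\item[(i)] $(\rho,{\bf u})$ is a $C^N$ solution of \eqref{euler} in each of the regions $|{\bf x}|\leq R(t)$ (center included) and $|{\bf x}|\geq R(t)$;
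\item[(ii)] \eqref{rh} and \eqref{lax} hold along the curve.
\end{itemize}
We call the inner part of the flow the \emph{core} and the outer part the \emph{inflow}.
\end{definition}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Continuation of focusing flows}\label{discussion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
When a radial wave focuses, a shock typically emerges from the center. The classical example is due to Guderley \cite{gud}; see \cite{jls} for a rigorous construction and \cite{cia} for radial stability of the converging phase. Jenssen and Tsikkou \cite{jt}, whose work is our starting point, constructed isothermal similarity flows which focus against a positive pressure. In three dimensions these flows reach a state $\rho=Cr^\beta$, $u\equiv\mathrm{const.}<0$, with $-2<\beta<0$, and continue as single-shock flows. Implosions from $C^\infty$ data were later found in \cite{mrrs,bcg,csv}.

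This raises the question of whether the equations determine the flow after focusing. The uniqueness results we know of concern similarity solutions. For instance, Chen, Cialdea, Shkoller and Vicol \cite{ccsv} continue an implosion from \cite{csv} by a shock which is unique in that class. The radial existence theory for general data either removes a ball around the origin \cite{mmu} or rests on compactness \cite{cp,sch}, and it gives no uniqueness.

Among general weak solutions, convex integration shows that the energy inequality does not enforce uniqueness \cite{ds,cdk}, even for $C^\infty$ data \cite{ckms}. The method has recently been applied to one-dimensional systems with a convex entropy \cite{kru,psys}. It produces highly irregular solutions, and so leaves open whether uniqueness holds among flows built from smooth pieces and classical shocks. In the absence of radial symmetry there is numerical evidence against uniqueness of piecewise smooth flows \cite{ell}.

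\emph{We show that uniqueness fails already among radial single-shock flows, for every $\gamma\geq1$, and that for $\gamma>1$ it fails after the first singularity of a $C^\infty$ flow.} There are two families of examples.
\begin{itemize}
\item[(A)] For $\gamma\geq1$, the data at $t=0$ are bounded, stay away from vacuum, and are smooth for $r>0$. Near the origin they are as close as we please, in relative terms, to the uniform inflow of Noh's problem \cite{noh}. For $\gamma=1$ they may instead be taken close to a profile $\rho=Cr^\beta$, $u\equiv\mathrm{const.}$, of the form reached in \cite{jt}.
\item[(B)] For $\gamma>1$, the flow is $C^\infty$ for $t<0$, and its density vanishes only at the center. The velocity gradient blows up there at $t=0$.
\end{itemize}
In each case there is a continuum of single-shock flows for $t>0$. In particular, no admissibility condition which accepts Lax shocks can restore uniqueness. We are not aware of an earlier proof of non-uniqueness for \eqref{euler} among piecewise smooth flows. Similarity flows with a vacuum point, a gradient blowup, and a subsequent shock have been constructed by Shao, Wang, Wei and Zhang; see the account in \cite[Section 1.2]{ccsv}.

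The mechanism is as follows. At high Mach number the shock moves much more slowly than sound travels in the core. The core then behaves like a ball of gas on whose surface the inflow exerts a prescribed total force. Its acoustic modes decay when the inflow is uniform, as in the linear analysis of Noh's solution in \cite{vel}, but the loss per period is small. We modulate the force at twice the frequency of one mode, which then grows by parametric resonance \cite[\S27]{ll}. Since the core starts from a point, infinitely many periods have elapsed by any time $t>0$. The mode can therefore grow from zero to any small amplitude.

The principle that an instability acting on all scales yields non-uniqueness comes from incompressible flow \cite{js,vis,abc}; discretely self-similar data appear in a related role in \cite{pal}. Our tools are classical: majorants, a partial hodograph transformation, multipliers, averaging, and an invariant cone. The estimate of the inflow for $t<0$ is in the spirit of Grassin's work on expanding flows \cite{gra}.

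Section \ref{modes} selects the resonant mode. Section \ref{reference} constructs one exact single-shock flow, starting from its core. Section \ref{others} constructs the other cores which fit the same inflow. Section \ref{weak} assembles the solutions and states the result, Theorem \ref{main}. Section \ref{final} comments on its scope.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Acoustic modes of the core}\label{modes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We regard functions of $y\in[0,1]$ as radial functions on the unit ball $\BB\subset\RR^5$. Sobolev norms are taken over $\BB$, and
\[\Delta=\pa_y^2+\frac4y\pa_y,\qquad\langle f,g\rangle=\int_0^1fg\,y^4dy.\]
Consider a ball of gas in which the particle with label $y$ is located at radius $yh(\tau,y)$ and has specific volume $J=h^2(h+yh_y)$. If the total force on its surface is prescribed, then
\begin{equation}\label{model}
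h_{\tau\tau}=J^{1-\gamma}\,\frac{\Delta h+2h_y^2/h}{(h+yh_y)^2},\qquad\qquad h^2J^{-\gamma}=F(\tau)\quad\text{at }y=1.
\end{equation}
This will be the limiting problem for the core. Set $W(h)=\int_0^1\mathsf e(J)y^2dy$, where $\mathsf e'(J)=-J^{-\gamma}/\gamma$. An integration by parts shows that \eqref{model} has the weak form
\begin{equation}\label{modelweak}
\langle h_{\tau\tau},\vp\rangle+W'(h)\vp+\gamma^{-1}F\vp(1)=0\qquad\text{for all radial }\vp\in H^1.
\end{equation}
The Hessian $\fa=W''(1)$ is
\[\fa(f,g)=\langle f_y,g_y\rangle+\gamma_0f(1)g(1),\qquad\gamma_0=3-\frac2\gamma>0.\]
Let $e_j$ be its normalized radial eigenfunctions, so that $-\Delta e_j=\omega_j^2e_j$ and $e_j'(1)+\gamma_0e_j(1)=0$, with $0<\omega_1<\omega_2<\cdots$. In terms of $j_1(x)=(\sin x-x\cos x)/x^2$, the function $e_j$ is a multiple of $j_1(\omega_jy)/y$. The $\omega_j$ are the positive roots of
\begin{equation}\label{roots}
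(\gamma x^2-2)\sin x+2x\cos x=0.
\end{equation}
Given an index $m$, we put
\[\omega=\omega_m,\qquad\Omega=2\omega,\qquad H(y)=\frac{3j_1(\Omega y)}{\Omega y},\qquad \fb(f,g)=-W'''(1)(H,f,g).\]
Then $\Delta H=-\Omega^2H$ and $H(0)=1$. By Hardy's inequality, $\fb$ is bounded on $H^1\times H^1$.

\begin{lemma}\label{spec}
For all sufficiently large $m$ the following hold.
\begin{itemize}
\item[(i)] $\sin\Omega\neq0$.
\item[(ii)] $|\omega_j\pm\Omega|=\omega_l$ only if $j=l=m$ and the sign is negative.
\item[(iii)] $\mu:=\fb(e_m,e_m)/(4\omega)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\vartheta(x)\in(0,\pi)$ be the argument of $\gamma x^2-2+2ix$. Then \eqref{roots} reads $\sin(x+\vartheta(x))=0$, and
\[\vartheta'=-\frac{2\gamma x^2+4}{(\gamma x^2-2)^2+4x^2},\qquad 1+\vartheta'=\frac{x^2(\gamma^2x^2+4-6\gamma)}{(\gamma x^2-2)^2+4x^2}.\]
The positive function $x+\vartheta(x)$ starts at $\pi$, decreases until $x=\sqrt{6\gamma-4}/\gamma\leq\frac32$, and increases afterwards. It is less than $\pi$ at $x=\frac\pi2$. Hence
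\[\omega_j=j\pi-\vartheta_j,\qquad\vartheta_j:=\vartheta(\omega_j),\qquad\tfrac\pi2>\vartheta_1>\vartheta_2>\cdots\to0.\]
The derivative of $-\vartheta'$ with respect to $z=x^2$ has the sign of $-\gamma^3z^2-4\gamma^2z+12\gamma-8$, which is negative for $z\geq2$. So $\vartheta$ is strictly convex on $[\frac\pi2,\infty)$, and the sequence $\omega_j$ is strictly concave.

Take $m$ so large that $2\vartheta_m<\frac\pi2$. Then (i) is clear. For $j\geq l$, the number $\omega_j-\omega_l-\Omega$ is congruent modulo $\pi$ to $\vartheta_l-\vartheta_j+2\vartheta_m\in(0,\pi)$, so it is not zero. If $\omega_j+\omega_l=\Omega$, then $j+l=2m$ because $|\vartheta_j+\vartheta_l-2\vartheta_m|<\pi$. Strict concavity then forces $j=l=m$. This proves (ii).

For (iii), let $\xi=j_1(\omega y)$, $P=j_1(2\omega y)$, and $Df=y^{-2}(y^2f)_y$. We have $J=((yh)^3)_y/(3y^2)$, $\mathsf e''(1)=1$, and $\mathsf e'''(1)=-(\gamma+1)$. It follows that $\fb(e_m,e_m)$ is a positive multiple of
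\[I=(\gamma+1)\int_0^1DP\,(D\xi)^2y^2dy-\int_0^1\big[2DP\,(y\xi^2)_y+4D\xi\,(yP\xi)_y\big]dy+\frac2\gamma P(1)\xi(1)^2.\]
Here $D\xi=\sin(\omega y)/y$ and $(D\xi)_y=-\omega^2\xi$, with corresponding formulas for $P$. Integrating by parts, we get
\[I=(\gamma+1)\int_0^\omega\frac{\sin2x\,\sin^2x}{x}\,dx-12\int_0^\omega xj_1(2x)j_1(x)^2dx+O(\omega^{-2}).\]
The first integral tends to $\frac\pi8$ as $\omega\to\infty$. The second tends to zero, because
\[4xj_1(2x)j_1(x)^2=\frac{d}{dx}\Big[j_1(2x)\sin^2x-j_1(x)\sin x\sin2x-x^2j_1(2x)j_1(x)^2\Big].\]
Thus $I\to(\gamma+1)\pi/8$.
\end{proof}

We fix such an $m$ for the rest of the paper.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of a pulsating accretion flow}\label{reference}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Scales}
We use an acoustic time $\tau$, which tends to $-\infty$ as $t\downarrow0$. The core will have radius close to $\ell(\tau)$ and density close to $\rho_*(\tau)$, and it will pulsate with relative amplitude of order $\ve(\tau)$. The inflow speed will be close to $V(\tau)$. These functions are related by
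\begin{equation}\label{scales}
\delta=\ve^2,\quad c_*=\rho_*^\theta,\quad V=\frac{c_*}{\gamma\delta},\quad(\rho_*\ell^3)'=3\delta\rho_*\ell^3,\quad t=T(\tau)=\int_{-\infty}^\tau\frac{\ell}{c_*}\,d\tau'.
\end{equation}
We treat two choices simultaneously.

\smallskip
\noindent{\bf Case A.} Here $\gamma\geq1$ and $\ve$ is constant. We take $\beta=0$ if $\gamma>1$, and $\beta\in(-3,0]$ if $\gamma=1$, and set
\[\ell=\exp\big(3\delta\tau/(3+\beta)\big),\qquad\rho_*=\ell^\beta.\]
Then $c_*=1$ and $V$ is constant.

\smallskip
\noindent{\bf Case B.} Here $\gamma>1$. We fix $0<s<\min(\theta,\frac14)$ and set, for $\tau<0$,
\[\ve=|\tau|^{-1/4},\qquad V=\exp\big(-|\tau|^{1/2-s}\big),\qquad\rho_*\ell^3=\exp\big(-6|\tau|^{1/2}\big).\]
Both $\ell$ and $T$ are then of the form $\exp(-(2+o(1))|\tau|^{1/2})$.

\smallskip
We always assume that $\ve$ is small. In Case B this means that $\tau$ is restricted to a half-line $\tau\leq\tau_1$ with $-\tau_1$ large. For a function of the scaled variables, the notation $O(\ve^j)$ means that the function and its derivatives, up to any order fixed in advance, are bounded by $C\ve^j$. Constants never depend on $\tau$ or $\ve$, and $o(1)$ denotes a quantity which tends to zero with $\ve$.

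In both cases $\int_{-\infty}^{\tau_1}\ve\,d\tau=\infty$, and the logarithmic derivatives of $\ve$, $\rho_*$, $c_*$, $\ell$, $V$ are $O(\delta)$. We write
\[\kappa=\ell'/\ell,\qquad\varkappa=c_*'/c_*,\qquad\alpha=V'/(\delta V).\]
In Case A, $\alpha=0$. In Case B, $\alpha=(\frac12-s)|\tau|^{-s}$, so that
\begin{equation}\label{alpha}
\ve+\delta^{2\theta}=o(\alpha).
\end{equation}

\subsection{The core}
Put $r=\ell x$ and $\rho=\rho_*\varrho$. Define a label $q$ by writing the mass function which vanishes at the center as $\cM=\frac13\rho_*\ell^3q^3$. We describe the flow by $x=qg(\tau,q)$. By \eqref{scales}, the material derivative is $(c_*/\ell)\cD$ with $\cD=\pa_\tau-\delta q\pa_q$. Therefore
\begin{equation}\label{recover}
\varrho=\frac1{g^2(g+qg_q)},\qquad u=c_*(\cD+\kappa)(qg).
\end{equation}
Mass is conserved automatically, and the momentum equation becomes
\begin{equation}\label{core}
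(\cD+\varkappa-\delta)(\cD+\kappa-\delta)g=\varrho^{\gamma-1}\,\frac{\Delta g+2g_q^2/g}{(g+qg_q)^2},
\end{equation}
where $\Delta$ acts on $q$. A smooth solution which is even in $q$ and close to $1$ gives a flow which is smooth at the center.

\begin{lemma}\label{corelemma}
Equation \eqref{core} has a smooth solution on $\tau\leq\tau_1$, $|q|\leq2$, even in $q$, of the form
\[\bar g=1+\ve H(q)\cos\Omega\tau+O(\ve^2).\]
\end{lemma}

\begin{proof}
We prescribe $g=1+\ve\cos\Omega\tau$ and $g_q=0$ at $q=0$. When \eqref{core} is solved for $\Delta g$, the right-hand side is analytic and contains $g_{qq}$ only through $\delta^2q^2g_{qq}$. For $g=\sum g_j(\tau)q^j$, it therefore expresses $(j+2)(j+5)g_{j+2}$ in terms of $g_0,\dots,g_{j+1}$ and their derivatives. This gives a unique formal solution, which is even by symmetry.

Fix $\tau_0$ and let $\ve_0=\ve(\tau_0)$. Introduce a parameter $z$ by multiplying $\delta$, $\kappa$, $\varkappa$ by $(z/\ve_0)^2$, and by replacing $\ve$ in the data with $z+(z/\ve_0)^2(\ve-\ve_0)$. Our problem corresponds to $z=\ve_0$. The new data and coefficients are holomorphic for $|\tau-\tau_0|<1$, $|z|<1$, with bounds independent of $\tau_0$ and $\ve_0$. In the recursion for $g-1$, replace the data and the right-hand side by majorants, and replace $j+5$ by $j+1$. The result is the recursion for a non-characteristic analytic Cauchy problem. Its solution converges by the Cauchy-Kovalevskaya theorem, and it majorizes ours. Hence $g$ is holomorphic and uniformly bounded for $|\tau-\tau_0|,|q|,|z|<2q_0$, with $q_0>0$ fixed. Its expansion in $z$ begins with $1+zH\cos\Omega\tau$. This proves the claim for $|q|\leq q_0$.

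For $q_0\leq q\leq2$, \eqref{core} is a quasilinear wave equation in two variables, in which we may take $q$ as the evolution variable. Its speeds are close to $\pm1$. The function $1+\ve H\cos\Omega\tau$ satisfies the equation, and matches the Cauchy data at $q_0$, up to $O(\ve^2)$. The standard estimates for small solutions on bounded domains of determinacy complete the proof.
\end{proof}

\subsection{The shock}
We place a shock along a curve $q=Q(\tau)$, and require that the gas enter it with relative speed $\dot R-u_+=V$. Write $\rho_+=\gamma\delta^2\rho_*n$, so that $\jmath=\delta\rho_*c_*n$. Then \eqref{rh} is equivalent to
\[n\big(1-\gamma\delta^2n/\bar\varrho\big)=\bar\varrho^{\,\gamma}-(\gamma\delta^2n)^\gamma,\qquad Q'=\delta\,(n\bar g^2-Q),\]
where $\bar\varrho$ is the scaled density belonging to $\bar g$. The first equation determines $n=\bar\varrho^{\,\gamma}+O(\delta^2)$. Thus $n\bar g^2=1+\ve f(q)\cos\Omega\tau+O(\ve^2)$ for a smooth function $f$. With $Q=1+\delta\ve f(1)\Omega^{-1}\sin\Omega\tau+Q_1$, the second equation gives
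\[|Q_1'+\delta Q_1|\leq C\delta\,(\ve|Q_1|+\ve^2).\]
As $\ve$ is non-decreasing, the region $|Q_1|\leq2C\ve^2$ is forward invariant. Letting the initial time tend to $-\infty$, we obtain a solution in this region for all $\tau\leq\tau_1$. Its derivatives are controlled by the equation, so $Q=1+O(\ve^2)$.

The shock is located at $x=S(\tau):=Q\bar g(\tau,Q)=1+O(\ve)$, and $\dot R=c_*O(\ve)$. We define
\begin{equation}\label{force}
F(\tau):=S^2\,\bar\varrho(\tau,Q)^\gamma=1+\ve F_1\cos\Omega\tau+O(\ve^2),
\end{equation}
where $F_1$ is a constant.

\subsection{The inflow}
The values $(\rho_+,u_+)$ just found serve as Cauchy data for the inflow. We compare it with free streaming by introducing the label $\sigma=\sigma(t,r)$ through
\[r=V(\sigma)\big(T(\sigma)-t\big).\]
Then
\begin{equation}\label{Gamma}
V\,dt=\Gamma\,d\sigma-dr,\qquad\Gamma(\sigma,r)=\frac{\ell}{\gamma\delta}+\alpha\delta r,
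\end{equation}
where the scales are now evaluated at $\sigma$. For bounded $x$ we have $\sigma=\tau+O(\delta)$.

Let $v=u+V(\sigma)$, and take $(\sigma,r)$ as independent variables. For $\gamma>1$ we set $w_\pm=v\pm c/\theta$, and \eqref{char1} becomes
\begin{equation}\label{E1}
\pa_rw_\pm=\frac{(v\pm c)(\pa_\sigma w_\pm-V')/\Gamma\mp2c(V-v)/r}{V-v\mp c}.
\end{equation}
For $\gamma=1$ we set $w_\pm=v\pm\log(r^2\rho/\mathrm{const.})$, and \eqref{char2} becomes
\begin{equation}\label{E2}
\pa_rw_\pm=\frac{(v\pm1)\pa_\sigma w_\pm/\Gamma-2/r}{V-v\mp1}.
\end{equation}
Put $Y_0=\ve+\delta^{2\theta}$ if $\gamma>1$, and $Y_0=\ve$ if $\gamma=1$. Let $\theta_0=\min(1,\theta)$.

\begin{lemma}\label{inflow}
For $\ve$ small, the Cauchy data on the shock extend to a smooth solution on $\ell/3\leq r\leq VT$ in Case A, and on $r\geq\ell/3$ in Case B. For each $k\geq1$, and $\ve$ small depending on $k$,
\begin{equation}\label{wbound}
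\sum_{j\leq k}|\pa_\sigma^jv|\leq Cc_*Y_0\Big(\frac{\ell}{\delta\Gamma}\Big)^{\theta_0/2}.
\end{equation}
For $\gamma>1$ the same bound holds for $c$, and $c>0$.
\end{lemma}

\begin{proof}
It suffices to work near a given $\sigma_0$, since the local solutions agree by uniqueness. We use an interval $|\sigma-\sigma_0|\leq L$, with $L$ large and fixed, and shrink it at the maximal characteristic speed as $r$ varies. On this interval all scales vary by factors $1+O(\delta)$. In the estimates we evaluate them, and $\Gamma$, at $\sigma_0$. For $\gamma=1$ we take the constant in $w_\pm$ to be $\delta^2\rho_*\ell^2$.

On the shock, $w_\pm/c_*=O(Y_0)$. For $\frac14\leq r/\ell\leq4$, the system for $w_\pm/c_*$ in the variables $(\sigma,r/\ell)$ is diagonal, with uniformly smooth coefficients and speeds $O(\delta^2)$. Its right-hand side at $w=0$ vanishes if $\gamma>1$ and is $O(\delta)$ if $\gamma=1$. The shock is a non-characteristic curve $r/\ell=1+O(\ve)$. So the solution exists in this zone, on both sides of the shock, and $w_\pm/c_*=O(Y_0)$ there.

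For $r\geq\ell$ define
\[Y(r)=c_*^{-1}\max_{j\leq k,\,\pm}\ \sup_\sigma|\pa_\sigma^jw_\pm|,\qquad\nu(r)=\delta/\Gamma.\]
Note that $\pa_r\log\Gamma=\alpha\nu$. As long as $Y\leq1$, the characteristic speeds are bounded by $C\nu Y$ if $\gamma>1$, and by $C\nu$ if $\gamma=1$.

Let $\gamma>1$. Up to factors $1+O(\delta)$, the undifferentiated terms in \eqref{E1} are
\[-\alpha\nu(v\pm c)\mp\frac{2c}r=-\frac{A_1+A_2}2\,w_\pm-\frac{A_1-A_2}2\,w_\mp,\qquad A_1=\alpha\nu,\quad A_2=\theta\Big(\alpha\nu+\frac2r\Big).\]
They damp the maximum norm at the rate $\min(A_1,A_2)\geq\theta_0\alpha\nu$. We differentiate \eqref{E1} up to $k$ times in $\sigma$ and follow characteristics. For the upper right derivative of $Y$ this gives
\begin{equation}\label{Yineq}
Y'\leq-\theta_0\alpha\nu Y+C\delta\Big(\alpha\nu+\frac1r\Big)Y+C\nu Y^2.
\end{equation}
For $\gamma=1$, \eqref{E2} gives in the same way $Y'\leq C\nu Y+C\delta/r$.

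In Case A we have $r\leq C\ell/\delta^2$. Hence $\int\nu\,dr\leq C$ and $\int\delta r^{-1}dr\leq C\delta|\log\delta|=o(\ve)$. Both inequalities then give $Y\leq CY_0$.

In Case B, assume $Y\leq C'Y_0$ for a large constant $C'$. By \eqref{alpha}, $C\delta\alpha\nu+C\nu Y\leq\frac14\theta_0\alpha\nu$. For $r\geq\ell/\delta^2$ we have $\nu\geq1/(2r)$, so also $C\delta/r\leq\frac14\theta_0\alpha\nu$. Over the remaining range, $\int\delta r^{-1}dr=o(1)$. Thus \eqref{Yineq} yields
\[Y(r)\leq2Y(\ell)\big(\Gamma(\ell)/\Gamma(r)\big)^{\theta_0/2},\]
which improves the assumption. It also gives $\int\nu Y\,dr\leq CY_0/\alpha$.

In both cases we have shown that
\begin{equation}\label{nuY}
\int\nu Y\,dr=o(1).
\end{equation}
The characteristics move a bounded distance in $\sigma$, so the interval does not close up. The bounds with $k=1$ give existence on the stated range, and those for general $k$ give \eqref{wbound}. Finally, for $\gamma>1$ the function $c$ solves a homogeneous linear transport equation, so it stays positive.
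\end{proof}

We next estimate the density. By \eqref{Gamma},
\[r^2\rho\,(dr-u\,dt)=\Pi\,(d\sigma+\zeta\,dr),\qquad\Pi:=r^2\rho\,\Gamma\Big(1-\frac vV\Big),\quad\zeta:=\frac{v}{\Gamma(V-v)}.\]
Since this form is closed,
\begin{equation}\label{Pi}
(\pa_r-\zeta\pa_\sigma)\log\Pi=\pa_\sigma\zeta.
\end{equation}
On the shock, $\Pi=\delta\rho_*\ell^3(F+O(\ve^2))$. The function $\zeta$ and its $\sigma$-derivatives are bounded by $C\nu Y$. It follows from \eqref{nuY} that, throughout the inflow,
\begin{equation}\label{density}
\rho=\frac{\delta\rho_*\ell^3}{r^2\Gamma}\,(1+o(1)),\qquad|\pa_\sigma^j\log\Pi|\leq C_j\quad(j\geq1).
\end{equation}
For $r$ comparable to $\ell$, \eqref{Pi} also gives $\ell\pa_r\log\Pi=O(\delta^2)$. Returning to the variables $(\tau,x)$, we conclude that the inflow satisfies
\begin{equation}\label{near}
x^2\frac{\rho}{\rho_*}=\gamma\delta^2\big(F(\tau)+O(\ve^2)\big),\qquad\frac u{c_*}=-\frac1{\gamma\delta}+O(1)\qquad\text{for }\tfrac12\leq x\leq2.
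\end{equation}

In Case A the line $t=0$ is $r=VT$, and $VT/\ell$ is constant. So \eqref{wbound} and \eqref{density} give, for a constant $\rho_0>0$,
\begin{equation}\label{dataA}
\rho(0,r)=\rho_0r^\beta(1+o(1)),\qquad u(0,r)=-V(1+o(1)).
\end{equation}

\subsection{The flow for $t<0$ in Case B}\label{before}
In Case B the inflow is also defined for $t<0$ and small $r>0$. Let $t$ range over a compact subset of $(-\infty,0)$, and let $r\downarrow0$. Then $\sigma\to-\infty$, so \eqref{wbound} eventually applies for every $k$. Moreover $V(\sigma)$ is comparable to $r$, and $\Gamma\geq\alpha\delta r\geq r^2$. By our choice of scales, $\ell(\sigma)$ and $T(\sigma)$ vanish faster than every power of $r$. By \eqref{wbound} and \eqref{density}, the same is true of $\rho$, $c$, $v$, and
\[u-\frac rt=v-\frac{VT}{t}.\]
The derivatives with respect to the original variables $t$ and $r$ are $V\Gamma^{-1}\pa_\sigma$ and $\pa_r+\Gamma^{-1}\pa_\sigma$, and $\pa_r$ can be eliminated by \eqref{E1} and \eqref{Pi}. Each derivative therefore costs at most a fixed power of $r$.

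Consequently $\rho$, $c$ and ${\bf u}-{\bf x}/t$ extend to $C^\infty$ functions of $(t,{\bf x})$ for $t<0$, and they vanish to infinite order at ${\bf x}=0$. In particular $\nabla{\bf u}(t,0)=t^{-1}I$ blows up at $t=0$.

\medskip
\noindent{\bf Summary.} We now have an exact single-shock flow near $(t,r)=(0,0)$. Its inflow extends inward past the shock, as far as $x=\frac12$. By \eqref{near}, the ram force $r^2\rho u^2$ is almost independent of $r$ near the shock.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of other flows with the same inflow}\label{others}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We keep the inflow fixed, and look for other solutions of \eqref{core} which join it across a shock.

\subsection{Reduction to a fixed ball}
Define $q^+(\tau,x)$ for $\frac12\leq x\leq2$ by
\[(q^+)^3=Q^3+3\int_S^x\tilde x^2\,\frac{\rho}{\rho_*}\,d\tilde x,\]
where $\rho$ is the density of the inflow. By \eqref{rh}$_1$, $\frac13\rho_*\ell^3(q^+)^3$ is a mass function for the inflow. By \eqref{near}, $q^+=1+O(\ve^2)$. For cores with $g$ close to $1$ in $C^1$, the jump conditions \eqref{rh2} take the form
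\begin{equation}\label{jump}
q=q^+(\tau,x),\qquad x^2\varrho^\gamma=F(\tau)+O(\ve^2).
\end{equation}
The last term is a smooth function of $\tau$, $x$, and the inner values of $\varrho$ and $u/c_*$.

Let $\chi(x)$ be a smooth function which equals $0$ for $x\leq\frac35$ and $1$ for $x\geq\frac45$. We introduce a new label $y$ and a new unknown $h(\tau,y)$ by
\[q=y\,\big[1+\chi(x)(q^+(\tau,x)-1)\big],\qquad x=yh(\tau,y).\]
The first condition in \eqref{jump} now says that the shock is at $y=1$.

For $y\leq\frac12$ we have $q=y$ and $h=g$. The left-hand side of \eqref{core} then differs from $h_{\tau\tau}$ by $O(\ve^2)$ multiples of $h$, $h_\tau$, $yh_y$, $yh_{\tau y}$ and $y^2h_{yy}=y^2\Delta h-4yh_y$. Away from the center, the change of variables is a point transformation which differs from the identity by $O(\ve^2)$, and such a transformation preserves quasilinearity. Solving \eqref{core} for $h_{\tau\tau}$, and \eqref{jump}$_2$ for $h_y$, we arrive at
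\begin{equation}\label{ibvp}
h_{\tau\tau}=a\Delta h+2bh_{\tau y}+d\quad\text{in }\BB,\qquad h_y=G(\tau,h,h_\tau)\quad\text{at }y=1.
\end{equation}
Here $a$, $b/y$ and $d$ are smooth functions of $\tau$, of the position in $\BB$, and of $(h,h_\tau,\nabla h)$ near $(1,0,0)$. These functions and $G$ differ by $O(\ve^2)$ from their counterparts in \eqref{model}, with $F$ given by \eqref{force}.

The core of Section \ref{reference} gives a solution $\bar h=1+\ve H\cos\Omega\tau+O(\ve^2)$ of \eqref{ibvp}. For another solution $h=\bar h+\psi$, subtraction gives
\begin{align}
\cP\psi:=\psi_{\tau\tau}-a\Delta\psi-2b\psi_{\tau y}&=\ve\cos(\Omega\tau)\,(a_0\psi+a_2y\psi_y)+\cR\cdot(\psi,\psi_\tau,\nabla\psi),\label{pert}\\
\psi_y+\gamma_0\psi&=\ve\cos(\Omega\tau)\,a_3\psi+\cR\cdot(\psi,\psi_\tau)\qquad\text{at }y=1,\label{pertbc}
\end{align}
with
\[a=1+\ve a_1\cos\Omega\tau+\cR,\qquad b=y\cR.\]
The $a_j$ are fixed smooth radial functions. The symbol $\cR$ denotes various smooth functions of $\tau$, the position, and $(\psi,\psi_\tau,\nabla\psi)$, which have uniformly bounded derivatives and are $O(\ve^2)$ at $(\psi,\psi_\tau,\nabla\psi)=0$. In \eqref{pertbc} they do not depend on $\nabla\psi$.

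Fix $k\geq10$ and let
\[\|\psi\|_k^2=\sum_{j\leq k}\|\pa_\tau^j\psi(\tau)\|_{H^{k-j}}^2.\]
In the next two subsections $\psi$ is a smooth radial solution with
\begin{equation}\label{small}
\|\psi\|_k\leq\ve^2.
\end{equation}
Each $\cR$, evaluated along $\psi$, then satisfies $\|\cR\|_{k-1}\leq C\ve^2$. All products below are estimated by Sobolev's inequality, since $k$ is so large that at most one factor fails to be bounded in $L^\infty$. In particular, for $j\leq k-2$,
\begin{equation}\label{rough}
\|\pa_\tau^j(\psi_{\tau\tau}-\Delta\psi)\|_{H^{k-2-j}}+|\pa_\tau^j(\psi_y+\gamma_0\psi)(\tau,1)|\leq C\ve\|\psi\|_k.
\end{equation}

\subsection{The highest derivatives}
The usual energy estimate would allow growth at a rate $C\ve$, which is of the same order as the instability we are looking for. The next lemma removes this growth at top order. It uses Lemma \ref{spec}(i), which says that the forcing is not in resonance with the round trip of a sound ray.

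\begin{lemma}\label{top}
There is an energy $\cE(\tau)$, with $C^{-1}\|\psi\|_k^2\leq\cE\leq C\|\psi\|_k^2$, such that
\[\cE'\leq C\cN,\qquad\text{where }\ \cN:=\ve\|\psi\|_{k-1}\|\psi\|_k+\ve^2\|\psi\|_k^2.\]
\end{lemma}

\begin{proof}
Let $\Psi=\pa_\tau^{k-1}\psi$. By \eqref{rough} and elliptic regularity for the Robin problem,
\[\|\pa_\tau^j\psi\|_{H^{k-j}}\leq C\|\pa_\tau^{j+2}\psi\|_{H^{k-j-2}}+C\ve\|\psi\|_k\qquad(j\leq k-2).\]
By descending induction on $j$, $\|\psi\|_k^2$ is comparable to $\|\Psi_\tau\|_{L^2}^2+\fa(\Psi,\Psi)$.

Apply $\pa_\tau^{k-1}$ to \eqref{pert}. The only commutator which is both of top order and of size $\ve$ is $(k-1)a_\tau\pa_\tau^{k-2}\Delta\psi$. By \eqref{rough} we may replace $\pa_\tau^{k-2}\Delta\psi$ by $\Psi_\tau$ in this term. Thus
\begin{equation}\label{comm}
\cP\Psi=\ve\big[-(k-1)\Omega\sin(\Omega\tau)\,a_1\Psi_\tau+\cos(\Omega\tau)\,a_2y\Psi_y\big]+\Phi,
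\end{equation}
with $\|\Phi\|_{L^2}\|\psi\|_k\leq C\cN$. Similarly, at $y=1$,
\begin{equation}\label{commbc}
\Psi_y=-\gamma_0\Psi+\ve\sum_{j\leq k-1}b_j(\tau)\pa_\tau^j\psi+\Phi_1,\qquad|\Phi_1|\leq C\ve^2\big(|\Psi_\tau|+\|\psi\|_k\big),
\end{equation}
where the $b_j$ and their derivatives are bounded. The trace inequality gives
\begin{equation}\label{trace}
\sum_{j\leq k-1}|\pa_\tau^j\psi(\tau,1)|^2\leq C\|\psi\|_{k-1}\|\psi\|_k.
\end{equation}

Writing $\dv f=y^{-4}(y^4f)_y$, we have the identities
\begin{align*}
\Psi_\tau\cP\Psi&=\pa_\tau\tfrac12(\Psi_\tau^2+a\Psi_y^2)-\dv(b\Psi_\tau^2+a\Psi_\tau\Psi_y)+(\dv b)\Psi_\tau^2-\tfrac12a_\tau\Psi_y^2+a_y\Psi_\tau\Psi_y,\\
\Psi_y\cP\Psi&=\pa_\tau(\Psi_\tau\Psi_y-b\Psi_y^2)-\dv\tfrac12(\Psi_\tau^2+a\Psi_y^2)+\tfrac2y(\Psi_\tau^2-a\Psi_y^2)+(b_\tau+\tfrac12a_y)\Psi_y^2,\\
\Psi\cP\Psi&=\pa_\tau(\Psi\Psi_\tau-2b\Psi\Psi_y)-\dv(a\Psi\Psi_y)-\Psi_\tau^2+a\Psi_y^2+2b\Psi_\tau\Psi_y+(2b_\tau+a_y)\Psi\Psi_y.
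\end{align*}
Multiply them by $1+\ve f_1$, $\ve f_2-\Lambda\ve^2y$ and $\ve f_3$, respectively, and integrate the sum against $y^4dy$. Here $\Lambda$ is a constant, and $f_j=\operatorname{Re}(e^{i\Omega\tau}\hat f_j(y))$ with smooth $\hat f_j$. We take $\hat f_1$, $\hat f_3$ even and $\hat f_2$ odd, with $\hat f_2(1)=0$. Let $\cE_0$ be the integral of the terms under $\pa_\tau$, with these weights. By \eqref{comm}, up to an error bounded by $C\cN$, the derivative $\cE_0'$ equals
\begin{multline}\label{bulk}
\mathcal B+\ve\int_0^1\Big[(\pa_\tau f_1-\pa_yf_2+\mathsf q_1)\frac{\Psi_\tau^2+\Psi_y^2}2+(\pa_\tau f_2-\pa_yf_1+\mathsf q_2)\Psi_\tau\Psi_y\\
+\Big(f_3-\frac{2f_2}y+\mathsf q_3\Big)(\Psi_\tau^2-\Psi_y^2)\Big]y^4dy.
\end{multline}
The boundary term is the value at $y=1$ of
\[\mathcal B=(1+\ve f_1)(b\Psi_\tau^2+a\Psi_\tau\Psi_y)-\tfrac12\Lambda\ve^2(\Psi_\tau^2+a\Psi_y^2)+\ve f_3a\Psi\Psi_y.\]
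The functions $\mathsf q_j=\operatorname{Re}(e^{i\Omega\tau}\hat{\mathsf q}_j(y))$ come from $a_1$ and $a_2$, and do not depend on the $f_j$. They are smooth; $\hat{\mathsf q}_1$, $\hat{\mathsf q}_3$ are even and $\hat{\mathsf q}_2$ is odd.

We now solve
\[\hat f_2'=i\Omega\hat f_1+\hat{\mathsf q}_1,\qquad\hat f_1'=i\Omega\hat f_2+\hat{\mathsf q}_2,\qquad\hat f_2(0)=\hat f_2(1)=0.\]
This is possible because the homogeneous system has the solution $(\hat f_1,\hat f_2)=(\cos\Omega y,i\sin\Omega y)$, and $\sin\Omega\neq0$. The required parities follow from $\hat f_2(0)=0$. With $f_3=2f_2/y-\mathsf q_3$, the integral in \eqref{bulk} vanishes.

It remains to treat $\mathcal B$. Insert \eqref{commbc}, and use
\[\Psi\Psi_\tau=\tfrac12(\Psi^2)_\tau,\qquad\Psi_\tau\pa_\tau^j\psi=(\Psi\pa_\tau^j\psi)_\tau-\Psi\pa_\tau^{j+1}\psi\quad(j\leq k-2).\]
The $\tau$-derivative of $(1+\ve f_1)a$ is bounded by $C\ve$. Hence \eqref{trace} gives
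\[\mathcal B\leq-\cE_1'+(C_0-\tfrac12\Lambda)\ve^2\Psi_\tau(\tau,1)^2+C\cN,\]
where $|\cE_1-\frac12\gamma_0\Psi(\tau,1)^2|\leq C\ve\|\psi\|_k^2$ and $C_0$ does not depend on $\Lambda$. Take $\Lambda=2C_0$ and $\cE=\cE_0+\cE_1$. This energy differs from $\frac12\|\Psi_\tau\|_{L^2}^2+\frac12\fa(\Psi,\Psi)$ by at most $C\ve\|\psi\|_k^2$, and the lemma follows.
\end{proof}

\subsection{The low modes}
In this subsection $E_l$ denotes any quantity bounded by $C\ve^l\|\psi\|_k$, where $C$ may depend on the mode or the test function. Both $h$ and $\bar h$ satisfy \eqref{modelweak}, apart from the $O(\ve^2)$ terms by which \eqref{ibvp} differs from \eqref{model}. We subtract the two identities and expand $W'$, using \eqref{small} for the terms quadratic in $\psi$. This gives
\begin{equation}\label{weakpsi}
\langle\psi_{\tau\tau},\vp\rangle+\fa(\psi,\vp)=\ve\cos(\Omega\tau)\,\fb(\psi,\vp)+E_2\qquad\text{for radial }\vp\in H^1.
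\end{equation}
Hence the amplitudes $z_j=\langle\psi_\tau+i\omega_j\psi,e_j\rangle$ satisfy
\[z_j'=i\omega_jz_j+\ve\cos(\Omega\tau)\,\fb(\psi,e_j)+E_2.\]

Let $\varpi\in\RR$ be such that $\varpi^2$ is not an eigenvalue. There is a radial $\phi\in H^1$ with
\[\fa(\vp,\phi)-\varpi^2\langle\vp,\phi\rangle=\fb(\vp,e_j)\qquad\text{for all radial }\vp\in H^1.\]
By \eqref{weakpsi}, the function $G_\varpi=\langle\psi_\tau+i\varpi\psi,\phi\rangle$ satisfies $G_\varpi'=i\varpi G_\varpi-\fb(\psi,e_j)+E_1$. For $j\neq m$, Lemma \ref{spec}(ii) allows us to set
\begin{equation}\label{Zj}
Z_j=z_j+\frac\ve2\big(e^{i\Omega\tau}G_{\omega_j-\Omega}+e^{-i\Omega\tau}G_{\omega_j+\Omega}\big).
\end{equation}
The terms of order $\ve$ cancel, so
\begin{equation}\label{neutral}
Z_j'=i\omega_jZ_j+E_2\qquad(j\neq m).
\end{equation}

For $j=m$, the value $\varpi=\omega-\Omega=-\omega$ is resonant. In defining $G_{-\omega}$ we therefore replace $\fb(\vp,e_m)$ by $\fb(\vp,e_m)-\fb(e_m,e_m)\langle\vp,e_m\rangle$. This functional vanishes at $e_m$, so $\phi$ exists by the Fredholm alternative. With $Z_m$ defined by \eqref{Zj}, we get
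\[Z_m'=i\omega Z_m+\tfrac12\ve e^{2i\omega\tau}\fb(e_m,e_m)\langle\psi,e_m\rangle+E_2.\]
Since $\langle\psi,e_m\rangle=(z_m-\bar z_m)/(2i\omega)$, the function $Z=e^{-i\omega\tau}Z_m$ satisfies
\[Z'=i\mu\ve\,(\bar Z-e^{2i\omega\tau}Z)+E_2.\]
The oscillating term is removed by passing to $\hat Z=(1+\frac{\mu\ve}{2\omega}e^{2i\omega\tau})Z$. For $Z_\pm=\operatorname{Re}\hat Z\pm\operatorname{Im}\hat Z$ we obtain
\begin{equation}\label{saddle}
Z_\pm'=\pm\mu\ve Z_\pm+E_2.
\end{equation}
This is the parametric resonance. Note that $Z_+$ is a bounded linear functional of $(\psi,\psi_\tau)\in L^2\times L^2$, and that it does not depend on $k$.

Finitely many modes control the lower-order norm in Lemma \ref{top}. Indeed, let $\eta>0$. By compactness of the Sobolev embeddings there are $j_0\geq m$ and $C_\eta$ such that, for radial $f$,
\[\|f\|_{H^l}\leq\eta\|f\|_{H^{l+1}}+C_\eta\sum_{j\leq j_0}|\langle f,e_j\rangle|\qquad(0\leq l\leq k-1).\]
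By \eqref{rough}, $\langle\pa_\tau^{l+2}\psi,e_j\rangle=-\omega_j^2\langle\pa_\tau^l\psi,e_j\rangle+E_1$ for $l\leq k-2$. Consequently
\begin{equation}\label{interp}
\|\psi\|_{k-1}\leq(C\eta+C_\eta\ve)\|\psi\|_k+C_\eta(Z_+^2+\Sigma)^{1/2},\qquad\Sigma:=Z_-^2+\sum_{j\leq j_0,\ j\neq m}|Z_j|^2.
\end{equation}

\subsection{Solutions issuing from $\tau=-\infty$}
We use the standard local theory for \eqref{ibvp}. Small, smooth, radial data for $\psi$ which vanish near $y=1$ satisfy all compatibility conditions, and they generate a smooth solution. This solution depends continuously on the data, and it persists as long as $\|\psi\|_{10}$ stays small. On bounded intervals of this kind, its higher norms are bounded in terms of their initial values. Small classical solutions are unique. By finite propagation speed, these facts reduce to two problems. One is the Cauchy problem for a quasilinear wave equation in $\RR^5$ \cite[Section 6.4]{hor}. The other is a one-dimensional problem near $y=1$, where the boundary is non-characteristic and the boundary condition determines the incoming wave \cite{ly}.

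\begin{proposition}\label{family}
Let $k\geq10$. There is $\eta_1>0$ such that the following holds for $\ve$ small. For each $z\in(0,\eta_1\ve(\tau_1)^2)$, problem \eqref{ibvp} has a solution $\bar h+\psi$ on $-\infty<\tau\leq\tau_1$ with $\|\psi\|_k\leq\ve^2$ and $Z_+(\tau_1)=z$. In Case B this solution is $C^\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: an invariant cone.} Assume \eqref{small}. Choose $\eta$ in \eqref{interp} small, which fixes $j_0$. Lemma \ref{top} then gives a constant $C_1$ such that, for $\ve$ small,
\[\cE'\leq\tfrac12\mu\ve\cE+C_1\ve(Z_+^2+\Sigma).\]
By \eqref{neutral} and \eqref{saddle}, $\Sigma'\leq C\ve^2\cE$. Hence $\cL=\cE+(C_1/\mu)\Sigma$, which is comparable to $\|\psi\|_k^2$, satisfies
\[\cL'\leq\mu\ve\cL+C_1\ve Z_+^2.\]
Fix $K\geq4C_1/\mu$, and then take $\ve$ small. In the cone $\cL\leq KZ_+^2$, \eqref{saddle} gives
\begin{equation}\label{growth}
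|Z_+'-\mu\ve Z_+|\leq\tfrac18\mu\ve|Z_+|.
\end{equation}
At a nonzero point of the boundary of the cone,
\[(KZ_+^2-\cL)'\geq\big(\tfrac74-1-\tfrac14\big)\mu\ve KZ_+^2>0.\]
So the cone is forward invariant. Inside it, $\|\psi\|_k\leq C|Z_+|$. We choose $\eta_1$ so that, in the cone, $|Z_+|\leq2\eta_1\ve^2$ implies \eqref{small} with strict inequality. By \eqref{growth}, a solution in the cone with $Z_+>0$ satisfies
\begin{equation}\label{ratio}
\big(\log(Z_+/\ve^2)\big)'\geq\tfrac12\mu\ve.
\end{equation}

\emph{Step 2: shooting.} Fix a smooth radial function $\vp_0$, vanishing near $y=1$, with $\langle\vp_0,e_m\rangle=1$. Let $\tau_0<\tau_1$ satisfy $e^{i\omega\tau_0}=1$, and prescribe
\[\psi(\tau_0)=0,\qquad\psi_\tau(\tau_0)=\lambda\vp_0,\qquad0\leq\lambda\leq\lambda_0:=\tfrac12\eta_1\ve(\tau_0)^2.\]
At $\tau_0$ we have $|Z_+-\lambda|\leq C\ve\lambda$ and $\cL\leq C\lambda^2$, with $C$ independent of $K$. The data thus lie in the cone, provided $K$ was chosen large enough. The solution exists and remains in the cone as long as $Z_+\leq2\eta_1\ve^2$.

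Consider the set of those $\lambda$ for which $Z_+<\eta_1\ve^2$ on all of $[\tau_0,\tau_1]$. It is relatively open and contains $0$. By \eqref{ratio} and $\int\ve\,d\tau=\infty$, it does not contain $\lambda_0$ when $-\tau_0$ is large. Let $[0,\lambda_*)$ be its component containing $0$. For $\lambda=\lambda_*$, the ratio $Z_+/\ve^2$ reaches $\eta_1$ exactly at $\tau_1$. Indeed, by \eqref{ratio} an earlier crossing would persist for nearby $\lambda$. The intermediate value theorem now gives $\lambda\in(0,\lambda_*)$ with $Z_+(\tau_1)=z$.

\emph{Step 3: the limit.} Let $\tau_0\to-\infty$. By \eqref{small}, a subsequence of these solutions converges in $C^{k-4}$ on compact sets. The limit solves \eqref{ibvp} for $\tau\leq\tau_1$, obeys \eqref{small}, and has $Z_+(\tau_1)=z$.

Finally consider Case B, and let $k'>k$. By \eqref{ratio}, $Z_+/\ve^2\to0$ as $\tau\to-\infty$, uniformly in $\tau_0$. Also $\ve\to0$. Step 1 with $k'$ in place of $k$ therefore applies to the same solutions on a half-line $\tau\leq\tau_{k'}$ which does not depend on $\tau_0$. It bounds $\|\psi\|_{k'}$ there, and the local theory extends the bound up to $\tau_1$. So the limit is $C^\infty$.
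\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Single-shock flows as weak solutions}\label{weak}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $E=\frac12\rho|{\bf u}|^2+\frac{\rho^\gamma}{\gamma(\gamma-1)}$ be the energy density. For $\gamma=1$ the last term is replaced by $\rho\log\rho$.

\begin{definition}\label{adm}
An \emph{admissible weak solution} on a time interval is a distributional solution of \eqref{euler} on all of $\RR^3$ such that $\rho$, $\rho{\bf u}$ and $E$ are continuous in time with values in $L^1_{loc}$, all fluxes are locally integrable, and $E_t+\dv((E+p){\bf u})\leq0$.
\end{definition}

We first extend the inflow to all large $r$. Choose $r_1>0$ so that it is defined at $t=0$ for $0<r\leq2r_1$. Keep its values for $r\leq r_1$, and continue them smoothly, with positive density, to the state $(\rho,u)=(1,0)$ for $r\geq2r_1$. For some $t_1>0$, these data generate a smooth flow on $|t|\leq t_1$, $r\geq r_1/2$. By finite propagation speed it agrees with the inflow for $r\leq3r_1/4$, once $t_1$ is small. Decreasing $t_1$ and $\tau_1$, we may assume that $t_1=T(\tau_1)$ and $2\ell(\tau_1)<r_1/2$.

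Now take any solution $h$ from Proposition \ref{family}, with $k$ large compared with a given $N$. Through \eqref{recover} it defines a $C^N$ core for $r\leq R(t):=\ell h(\tau,1)$. Outside, we use the fixed inflow. At the interface \eqref{rh2} holds, and \eqref{near} gives $\rho_->\rho_+$ and $u_->u_+$. By Section \ref{RH}, the result is a single-shock flow on $0<t\leq t_1$. It satisfies \eqref{euler} and the energy inequality on $(0,t_1)\times\RR^3$.

It remains to consider $t=0$. The velocity is bounded. In Case A the density near the origin is comparable to $r^\beta$ in the inflow, by \eqref{density}, and to $\ell^\beta$ in the core. It is thus at most a constant times $r^\beta$, with $\beta>-3$. In Case B the density is bounded. At each $r>0$ the flow is smooth up to $t=0$, and across it in Case B. By dominated convergence, $\rho$, $\rho{\bf u}$ and $E$ are continuous at $t=0$ in $L^1_{loc}$, and the fluxes are locally integrable. In Case B the flow is classical for $t<0$ by Section \ref{before}, so the boundary terms from the two sides of $t=0$ cancel in the weak formulation. In both cases we have an admissible weak solution.

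Finally, the flow determines its mass function, and hence $h$. Different values of $z$ therefore give different flows. By forward uniqueness for \eqref{ibvp}, they cannot agree on any interval $(0,t')$. We have proved the following.

\begin{theorem}\label{main}
Consider the Euler system \eqref{euler} in three space dimensions.
\begin{itemize}
\item[(A)] Let $\gamma\geq1$, $N\geq1$ and $\eta>0$. Let $\beta=0$, or, if $\gamma=1$, let $\beta\in(-3,0]$. There are radial data at $t=0$ which are $C^\infty$ with positive density for $r>0$, equal $(1,0)$ for large $r$, and satisfy
\[\Big|\frac{\rho(0,r)}{\rho_0r^\beta}-1\Big|+\Big|\frac{u(0,r)}{V}+1\Big|<\eta\qquad\text{for small }r>0,\]
with constants $\rho_0,V>0$, for which the following holds. On some interval $[0,t_1]$ there is a continuum of admissible weak solutions with these data, each of which is a single-shock flow of class $C^N$. If $\beta=0$, these solutions are bounded and stay away from vacuum.
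\item[(B)] Let $\gamma>1$. There are $t_1>0$ and a radial solution with $\rho,c,{\bf u}\in C^\infty([-t_1,0)\times\RR^3)$, which has $\rho>0$ for ${\bf x}\neq0$ and $(\rho,{\bf u})=(1,0)$ outside a ball, for which the following holds. The solution has a continuum of extensions to bounded admissible weak solutions on $[-t_1,t_1]$, each of which is a single-shock flow of class $C^\infty$ for $t>0$.
\end{itemize}
In both cases, any two of the solutions differ on every interval $(0,t')$.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Final remarks}\label{final}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
All of the ambiguity is created at the single point $(t,{\bf x})=(0,0)$. From any positive time onward, each solution is an ordinary shock front which is determined by its state at that time. The solutions differ in the amplitude of one standing sound wave in the core. By \eqref{ratio}, the relative size of this wave tends to zero as $t\downarrow0$. Thus even the rescaled flows have the same asymptotics at the point of focusing.

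The theorem has some limitations. The solutions are local in time, and we make no claim about which of them, if any, are limits of Navier-Stokes flows. In part (B) the density vanishes at the center before focusing, and the singularity is a blowup of the gradient rather than of the amplitude. We do not know whether radial uniqueness can fail for smooth data with density bounded below. Nor does the theorem apply to the exact similarity profiles of \cite{jt} or \cite{ccsv}, since the modulation of the inflow is essential to our argument. What part (A) shows is that a uniqueness theorem for isothermal power-law data cannot extend to all data within a fixed relative distance of them in the maximum norm.

\end{document}
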